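\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\MT}{\mathrm{MTSO}}
\newcommand{\cM}{\mathcal M}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\pt}{\mathrm{pt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Domination by surface bundles and symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification.} Primary: 57R17, 57R95;
Secondary: 55R10, 57R77, 57K20. \\
{\it Key words and phrases.} Domination, surface bundle, aspherical manifold,
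symplectic manifold, Steenrod problem, complex bordism.}

\begin{document}

\begin{abstract}
We prove that every closed oriented manifold is dominated by an iterated surface
bundle, and hence, in even dimensions, by an aspherical symplectic manifold. We then
solve the Steenrod problem for symplectic manifolds: an integral homology class of
positive even degree is represented by a closed connected symplectic manifold if and
only if it is represented by a stably complex one.
\end{abstract}

\maketitle

\section{Introduction}

A closed oriented manifold $N$ dominates another one $M$ of the same dimension if
there is a map $N\to M$ of non-zero degree. Thom \cite{Tho} showed that every integral
homology class has a multiple which is the image of a fundamental class, and one would
like to know how special the representing manifolds can be. They can be taken
aspherical \cite{DJ}, negatively curved \cite{On}, or among the finite coverings of a
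single manifold \cite{Ga}. Gromov \cite{Gr} suggested that products of surfaces might
suffice in even degrees. This was disproved by Kotschick and L\"oh \cite{KL}: no
product dominates a negatively curved manifold. K\"ahler manifolds do not suffice
either (cf.\ \cite{CT}).

Fine and Panov \cite{FP} proved that every closed oriented manifold of even dimension
is dominated by a symplectic manifold. They apply Ontaneda's hyperbolization
\cite{On}, pass to the twistor space, and cut down the dimension with Donaldson
hypersurfaces \cite{Do}. This method controls neither the degree nor the higher
homotopy groups, and it leaves two problems, which to our knowledge have remained
open. Is there a symplectic form of hyperbolization, that is, can the dominating
manifold be both symplectic and aspherical? And which degrees occur; more generally,
which integral homology classes are represented by symplectic manifolds? In this
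article we answer both.

For the first problem we show that Gromov's suggestion becomes true if the products are
allowed to be twisted. Every closed oriented manifold is dominated by an iterated
bundle of surfaces of genus at least two, with a degree which depends only on the
dimension (Theorem~\ref{towers}). Such bundles are aspherical, and in even dimensions
they are symplectic. The degree can be taken to be one for stably parallelizable
manifolds and for all 4-manifolds. Thus every closed oriented 4-manifold receives a map
of degree one from a surface bundle over a surface. In dimension three, domination by
surface bundles over the circle is well known (cf.\ \cite{Sa}, \cite{BW}).

For the second problem there is an evident necessary condition, since a symplectic
manifold is almost complex: the class must come from complex bordism. We prove that
this condition is sufficient (Corollary~\ref{steenrod}). In fact every reduced complex
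bordism class of positive even degree contains a connected symplectic manifold
(Theorem~\ref{bordism}). It follows that the degrees of the maps from symplectic
manifolds to a given $M$ are exactly the multiples of some power of two, and that all
degrees occur when the homology of $M$ has no 2-torsion (Theorem~\ref{degrees}). In
Section~\ref{examples} we also give manifolds, some of them spin, for which no odd
degree occurs. In dimension four we recall that symplectic domination with degree one,
without asphericity, has been attributed to Gompf, and we do not claim that case as new.

The main tool is the Madsen--Weiss theorem \cite{MW} for surfaces with a map to a
background space. It is due to Cohen and Madsen \cite{CM} when that space is simply
connected, and to Galatius and Randal-Williams \cite{GR1} in the generality that we
need. Such theorems have been used before to produce bundles with prescribed
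characteristic numbers (see for instance \cite{Eb}). Here the background space is the
manifold to be dominated, and the base of the resulting bundle becomes the background
space of the next step. As in \cite{FP}, we finally pass to Donaldson submanifolds.
The new point is that the symplectic class can be chosen so that the high power of the
line bundle needed in that construction does not affect the class represented
(Proposition~\ref{neutral}).

We do not know whether the manifolds in Corollary~\ref{steenrod} can always be chosen
aspherical. This is one of the questions listed at the end.

\section{Preliminaries and Conventions}\label{prelim}

Manifolds and bundles are smooth. A symplectic manifold carries the orientation and the
homotopy class of almost complex structures determined by its form. We identify
oriented plane bundles with complex line bundles. A {\it framed} manifold is one with a
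trivialization of its stable tangent bundle, so that the framed bordism group
$\Omega^{\fr}_m(Y)$ is the stable homotopy group $\pi^s_m(Y_+)$.

By a {\it surface bundle} $\pi:E\to B$ we mean an oriented bundle whose fibre is a
closed connected surface of genus at least two. Its vertical tangent bundle is denoted
by $T$.

\begin{definition}{\rm
A {\it tower} of dimension one is a circle, and a tower of dimension two is a closed
connected oriented surface of genus at least two. A tower of dimension $m\ge3$ is the
total space of a surface bundle over a tower of dimension $m-2$.}
\end{definition}

Towers are closed, connected and oriented. By the homotopy exact sequence they are
aspherical. Those of even dimension are symplectic, by the following construction of
Thurston \cite{Th}. Let $\pi:E\to B$ be a surface bundle over a closed symplectic
manifold $(B,\omega_B)$. The class $-c_1(T)$ is positive on the fibre, so it contains a
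closed form $\eta$ which restricts to an area form on every fibre. Then
\begin{equation}\label{thurston}
\omega=\eta+K\pi^*\omega_B
\end{equation}
is symplectic for all large $K$. The $\omega$-orthogonal complement of $T$ does not
depend on $K$, and on it $\omega/K$ tends to $\pi^*\omega_B$. Hence, for large $K$,
\begin{equation}\label{tangent}
TE\cong T\oplus\pi^*TB\quad\text{as complex vector bundles.}
\end{equation}

Next we fix the notation for complex bordism (cf.\ \cite{St}). A closed stably complex
manifold $N$ has a fundamental class $[N]\in\MU_*(N)$. A complex vector bundle $\xi$ has
an Euler class $e(\xi)$ in complex cobordism, and $e(\xi)\cap[N]$ is represented by the
zero set of a transverse section. For a connected space $Y$ and $x,y\in\MU_*(Y)$ we write
$$x\equiv y\quad\text{if}\quad x-y\in\MU_*\cdot[\pt].$$
This relation is preserved by induced maps and by cap products. Since $\MU_1=0$, a class
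$x\in\MU_2(Y)$ satisfies $x\equiv0$ if and only if its image in $H_2(Y;\Z)$ vanishes.

A surface bundle $\pi:E\to B$ gives an $\MU_*$-linear map
$\pi^!:\MU_j(B)\to\MU_{j+2}(E)$. It sends $P\to B$ to $P\times_BE\to E$, with the stable
complex structure $T\oplus TP$. This map is natural under pull-back of bundles, it
sends $[\pt]$ to the class of the fibre, and $\pi^*v\cap\pi^!z=\pi^!(v\cap z)$.

We shall use one more bordism theory. Let $\Theta_m(Y)$ be the bordism group of triples
$(N,L,f)$, where $N$ is a closed $m$-manifold, $L$ is an oriented plane bundle over $N$
together with a stable isomorphism between $TN$ and $L$, and $f:N\to Y$ is a map. By the
Pontryagin--Thom theorem,
$$\Theta_m(Y)=\pi_{m-2}(Z_Y),\qquad Z_Y=\MT(2)\wedge Y_+,$$
where $\MT(2)$ is the Thom spectrum of the negative of the universal bundle over
$\BSO(2)$. Taking $L$ trivial, respectively regarding $L$ as a complex line bundle, we
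obtain homomorphisms
\begin{equation}\label{maps}
\Omega^{\fr}_m(Y)\longrightarrow\Theta_m(Y)\longrightarrow\MU_m(\BSO(2)\times Y).
\end{equation}

Let $Y$ be a connected finite complex with a base point, and let $\Sigma_{g,1}$ be the
oriented surface of genus $g$ with one boundary circle. Consider the Borel construction
$$\cM(Y)=\coprod_{g\ge0}\mathrm{Map}\big((\Sigma_{g,1},\partial),(Y,*)\big)
/\!\!/\,\mathrm{Diff}_\partial(\Sigma_{g,1}).$$
Boundary connected sum makes it, up to homotopy equivalence, a homotopy commutative
topological monoid. After capping the boundaries with discs, a map $\beta:B\to\cM(Y)$
gives a bundle $E\to B$ of closed surfaces and a map $\varphi:E\to Y$. The fibrewise
Pontryagin--Thom construction defines
$$\alpha:\cM(Y)\longrightarrow\Omega^\infty Z_Y .$$
Up to homotopy, it turns multiplication by a fixed element of $\cM(Y)$ into translation
by a constant. The evaluation map $\Sigma^\infty(\Omega^\infty Z_Y)_+\to Z_Y$ induces
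$\varepsilon:\Omega^{\fr}_k(\Omega^\infty Z_Y)\to\Theta_{k+2}(Y)$. If $B$ is closed and
framed, then by construction
\begin{equation}\label{PT}
\varepsilon[B,\alpha\circ\beta]=[E,T,\varphi].
\end{equation}

The following three known theorems will be needed. The first is obtained from the main
results of \cite{GR1}, for the tangential structure $\BSO(2)\times Y\to\mathrm{BO}(2)$,
together with \cite{GMTW} and the group completion theorem \cite{MS}; see also
\cite{GR2}. We stress that $Y$ need not be simply connected.

\begin{theorem}[Galatius--Randal-Williams]\label{GRW}
Let $s_1,s_2,\dots$ be a sequence in $\cM(Y)$ which meets every component infinitely
often, and let $\cM_\infty(Y)$ be the telescope of the successive multiplications by the
$s_j$. Then $\alpha$, translated by a suitable constant at each stage, induces a map
$\alpha_\infty:\cM_\infty(Y)\to\Omega^\infty Z_Y$ which is an isomorphism in integral
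homology.
\end{theorem}

\begin{theorem}[Snaith \cite{Sn}, cf.\ \cite{MP}]\label{snaith}
The zero section $\BU(r)_+\to\MU(r)$ into the Thom space of the universal bundle has a
right inverse in the stable homotopy category.
\end{theorem}

\begin{theorem}[Donaldson \cite{Do}, Auroux \cite{Au}]\label{auroux}
Let $(A,\omega)$ be a closed symplectic manifold of dimension $2n+2r$, let $\Lambda$ be
a line bundle whose real Chern class is $[\omega]$, and let $\xi$ be a complex vector
bundle of rank $r$ over $A$. For all large $k$, the bundle $\xi\otimes\Lambda^k$ has a
transverse section whose zero set $S$ is a symplectic submanifold. The inclusion
$S\to A$ induces isomorphisms on $\pi_j$ for $j<n$.
\end{theorem}

These sections are asymptotically holomorphic and uniformly transverse. So along $S$
the derivative can be deformed to its complex linear part through surjections with
symplectic kernels. Hence $S$, with the almost complex structure given by $\omega$,
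represents $e(\xi\otimes\Lambda^k)\cap[A]$.

\section{Domination by Iterated Surface Bundles}\label{dom}

Put $d_m=\prod_{j=1}^{m-1}|\pi^s_j|$, where the $\pi_j^s$ are the stable homotopy groups
of spheres. They are finite by Serre's theorem.

\begin{theorem}\label{towers}
Every closed connected oriented manifold $M$ of dimension $m\ge1$ receives a map of
degree $d_m$ from a tower. If $M$ is stably parallelizable, or if $m\le4$, then $M$ also
receives a map of degree one from a tower.
\end{theorem}

Two lemmas prepare the proof. The first one provides the inductive step.

\begin{lemma}\label{step}
Let $Y$ be a connected finite complex, let $m\ge3$ and let $z\in\Theta_m(Y)$. Then there
are a closed connected framed manifold $B$ of dimension $m-2$, a surface bundle
$E\to B$ with fibre $F$, and a map $\varphi:E\to Y$, such that
$$[E,T,\varphi]=z\qquad\text{and}\qquad\varphi_*[F]=0\ \text{ in }H_2(Y;\Z).$$
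\end{lemma}

\begin{proof}
Put $k=m-2\ge1$ and represent $z$ by a based map $S^k\to\Omega^\infty Z_Y$. With the
bounding framing of $S^k$, this map defines a class
$\zeta\in\Omega^{\fr}_k(\Omega^\infty Z_Y)$. We have $\varepsilon(\zeta)=z$, and the image
of $\zeta$ in $\Omega_k^{\fr}(\pt)$ is zero.

A homology isomorphism induces a bijection on components and an isomorphism on stable
homotopy groups. So by Theorem~\ref{GRW} there are a closed framed $k$-manifold $B$ and
a map $\beta_\infty$ from $B$ to one component of $\cM_\infty(Y)$ with
$[B,\alpha_\infty\circ\beta_\infty]=\zeta$. In particular $[B]=0$ in $\pi^s_k$. Adding a
sphere and doing framed $0$-surgeries, we may assume that $B$ is non-empty and
connected. Since $B$ is compact, $\beta_\infty$ deforms into a finite stage of the
telescope, which gives a map $\beta_0:B\to\cM(Y)$.

Every class in $H_2(Y;\Z)$ is represented by a connected surface of genus at least two.
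Choose such a surface $s\in\cM(Y)$ representing the negative of the class of the fibre
of $\beta_0$, and put $\beta=\beta_0\cdot s$. Then $\beta$ determines a surface bundle
$E\to B$ and a map $\varphi$ with $\varphi_*[F]=0$. Up to homotopy, $\alpha\circ\beta$
differs from $\alpha_\infty\circ\beta_\infty$ by a constant $c\in\pi_0(Z_Y)$. Therefore
(\ref{PT}) gives
$$[E,T,\varphi]=\varepsilon(\zeta)+[B]\cdot c=z.\qedhere$$
\end{proof}

\begin{lemma}\label{four}
Let $M$ be a closed connected oriented $4$-manifold. There is a map $N\to M$ of degree
one such that $TN$ is stably isomorphic to an oriented plane bundle.
\end{lemma}

\begin{proof}
Let $N'$ be a connected sum of $M$ with copies of $\CP^2$ whose signature $\sigma$ is
divisible by four. Choose an integral lift $c'$ of $w_2(N')$. Then $c'^2\equiv\sigma$
modulo $8$, so $3\sigma-c'^2=8t$ for some integer $t$. Put $N=N'\#(S^2\times S^2)$, and
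let $c$ be the sum of $c'$ and the class $(2,2t)$ of $S^2\times S^2$. Then $c$ lifts
$w_2(N)$ and $c^2=3\sigma=p_1(N)$.

If $L$ is the plane bundle with Euler class $c$, the stable bundle $TN-L$ is spin and
has $p_1=0$. A stable spin bundle over $N$ is determined by the class $\frac12p_1$ in
$H^4(N;\Z)\cong\Z$. Hence $TN-L$ is trivial. Collapsing the added summands gives the map
to $M$.
\end{proof}

\noindent{\it Proof of Theorem \ref{towers}.}
We first show, by induction on $m$, the following statement.
\begin{itemize}
\item[$(*)$] If $Y$ is a connected finite complex and $y\in H_m(Y;\Z)$ is the image of
an element of $\Theta_m(Y)$, then $y=\varphi_*[A]$ for some tower $A$ and some map
$\varphi:A\to Y$.
\end{itemize}
For $m=1,2$ this holds for every homology class. Let $m\ge3$. By Lemma~\ref{step},
$y=(\varphi_0)_*[E]$, where $E\to B_0$ is a surface bundle over a closed connected
framed manifold and $\varphi_0:E\to Y$. The fundamental class of $B_0$ comes from
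$\Theta_{m-2}(B_0)$. So by induction there are a tower $B$ and a map $g:B\to B_0$ of
degree one. The pull-back $A=g^*E$ is a tower, and the induced map $A\to E$ has degree
one. Its composition with $\varphi_0$ proves $(*)$.

Now take $Y=M$. In the Atiyah--Hirzebruch spectral sequence for $\Omega_*^{\fr}(M)$, the
differentials leaving $H_m(M;\Z)$ take values in subquotients of
$H_{m-j-1}(M;\pi_j^s)$, for $1\le j\le m-1$. Hence $d_m[M]$ is represented by a framed
manifold, and $(*)$ applies to it. If $M$ is stably parallelizable, which is automatic
for $m\le3$, then $(*)$ applies to $[M]$ itself. For $m=4$ it does so by
Lemma~\ref{four}. \qed

\smallskip
In view of (\ref{thurston}), this solves the first problem of the introduction.

\begin{cor}\label{hyperbolization}
Every closed connected oriented manifold of even dimension is dominated by a closed
aspherical symplectic manifold.
\end{cor}

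One tower in each dimension is enough, if we allow finite coverings.

\begin{cor}\label{universal}
For every $m$ there is a tower $A_m$ such that each closed connected oriented
$m$-manifold is dominated by a finite covering of $A_m$.
\end{cor}

\begin{proof}
Gaifullin \cite{Ga} constructed a closed manifold $U$ with this property. Let $A_m$ be a
tower dominating $U$. If $U'\to U$ is a connected finite covering, its pull-back to
$A_m$ maps to $U'$ with non-zero total degree. So one of the components of the pull-back
dominates $U'$.
\end{proof}

\section{Symplectic Representatives of Bordism Classes}\label{sympl}

We turn to the second problem, which we solve in a stronger form.

\begin{theorem}\label{bordism}
Let $X$ be a connected CW complex, let $n\ge1$ and let $x\in\MU_{2n}(X)$. Then there are
a closed connected symplectic manifold $(S,\omega)$ of dimension $2n$ and a map
$f:S\to X$ with $f_*[S]\equiv x$. Moreover, $[\omega]$ vanishes on $\pi_2(S)$, and
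$\pi_j(S)=0$ for $1<j<n$.
\end{theorem}

The manifold $S$ will be the zero set of a section of $\xi\otimes\Lambda^k$ over a
tower. We have no control of $k$, so we need the terms of the Euler class which involve
$\Lambda$ to disappear in $X$. The next proposition arranges this.

\begin{prop}\label{neutral}
Let $Y$ be a connected finite complex, let $m\ge1$, and let $y\in\MU_{2m}(Y)$ be
represented by a framed manifold. Then there are a tower $A$ of dimension $2m$, a
symplectic form $\omega$ on $A$, a line bundle $\Lambda$ with real Chern class
$[\omega]$, and a map $\varphi:A\to Y$, such that
$$\varphi_*[A]\equiv y\qquad\text{and}\qquad
\varphi_*\big(e(\Lambda)^i\cap[A]\big)\equiv0\quad\text{for all }i\ge1.$$
\end{prop}

\begin{proof}
We argue by induction on $m$. If $m=1$, let $\varphi:A\to Y$ be a surface of genus at
least two representing the homology class of $y$, with an area form of total area one.
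Then $\varphi_*[A]\equiv y$. The second condition holds since $e(\Lambda)^i\cap[A]$ has
degree at most zero.

Let $m\ge2$. A framed representative of $y$ defines an element of $\Theta_{2m}(Y)$ with
trivial plane bundle. Apply Lemma~\ref{step} to it, obtaining $\pi_0:E\to B_0$, with
fibre $F$ and vertical bundle $T_0$, and $\varphi_0:E\to Y$. By (\ref{maps}), the class
of $(E,T_0,\varphi_0)$ in $\MU_{2m}(\BSO(2)\times Y)$ is $[\pt]\times y$. For $a\ge0$
define an $\MU_*$-linear map
$$t_a:\MU_*(B_0)\to\MU_*(Y),\qquad
t_a(z)=(\varphi_0)_*\big(e(T_0)^a\cap\pi_0^!z\big).$$
Since $\pi_0^![B_0]=[E]$, we get
\begin{equation}\label{top}
t_0[B_0]=y,\qquad t_a[B_0]=0\quad\text{for }a\ge1.
\end{equation}
We also have $t_0[\pt]\equiv0$, because $F$ is null-homologous in $Y$, and
$t_a[\pt]\equiv0$ for $a\ge1$, for degree reasons. Hence every $t_a$ preserves the
relation $\equiv$.

Now apply the induction hypothesis to the space $B_0$ and the framed class $[B_0]$. We
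obtain a symplectic tower $(B,\omega_B)$, a line bundle $\Lambda_B$ and a map
$g:B\to B_0$ with
\begin{equation}\label{base}
g_*[B]\equiv[B_0],\qquad g_*\big(e(\Lambda_B)^b\cap[B]\big)\equiv0\quad\text{for }b\ge1.
\end{equation}
Let $\pi:A=g^*E\to B$ be the induced bundle, with vertical bundle $T$, and let $\varphi$
be the composition $A\to E\to Y$. For a large integer $K$ give $A$ the form
(\ref{thurston}). Its class is the real Chern class of
$$\Lambda=T^{-1}\otimes\pi^*\Lambda_B^K.$$
By (\ref{tangent}) we have $[A]=\pi^![B]$. So the properties of $\pi^!$ give
$$\varphi_*\big(e(T)^a\,\pi^*e(\Lambda_B)^b\cap[A]\big)
=t_a\Big(g_*\big(e(\Lambda_B)^b\cap[B]\big)\Big).$$
By (\ref{top}) and (\ref{base}), this class is $\equiv y$ if $a=b=0$, and it is
$\equiv0$ otherwise.

Finally, the formal group law expresses $e(\Lambda)$ as a polynomial in the nilpotent
classes $e(T)$ and $\pi^*e(\Lambda_B)$, with coefficients in $\MU^*$ and without
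constant term. The same is then true of $e(\Lambda)^i$ for $i\ge1$, and the proposition
follows.
\end{proof}

\noindent{\it Proof of Theorem \ref{bordism}.}
We may assume that $X$ is finite. For some $r\ge1$, the class $x$ is represented by a
stable map $S^{2n+2r}\to X_+\wedge\MU(r)$. By Theorem~\ref{snaith} this map lifts to
$(X\times\BU(r))_+$. The lift factors through $Y_+$, where $Y$ is the product of $X$
with a finite-dimensional Grassmannian. Let $y\in\MU_{2n+2r}(Y)$ be the image of the
resulting element of $\Omega_{2n+2r}^{\fr}(Y)$. Denote by $p:Y\to X$ the projection and
by $\gamma$ the tautological bundle of rank $r$ over $Y$. The Euler class is the
pull-back of the Thom class by the zero section, so
\begin{equation}\label{lift}
p_*\big(e(\gamma)\cap y\big)=x.
\end{equation}

Apply Proposition~\ref{neutral} to $y$, obtaining $A$, $\omega$, $\Lambda$ and
$\varphi$. For large $k$, Theorem~\ref{auroux} with $\xi=\varphi^*\gamma$ gives a
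symplectic submanifold $S\subset A$ of dimension $2n$, which is connected since $n\ge1$.
Let $f$ be the restriction of $p\circ\varphi$ to $S$.

We have $\MU^*(Y\times\CP^\infty)=\MU^*(Y)[[u]]$, where $u$ is the Euler class of the
universal line bundle. Expanding in this ring the Euler class of the tensor product with
$\gamma$, and pulling back to $A$, we find classes $a_i\in\MU^*(Y)$, depending on $k$,
such that
$$e(\xi\otimes\Lambda^k)=\varphi^*e(\gamma)+\sum_{i\ge1}\varphi^*(a_i)\,e(\Lambda)^i.$$
The sum is finite. Therefore
$$f_*[S]=p_*\big(e(\gamma)\cap\varphi_*[A]\big)
+\sum_{i\ge1}p_*\Big(a_i\cap\varphi_*\big(e(\Lambda)^i\cap[A]\big)\Big)\equiv x,$$
by Proposition~\ref{neutral} and (\ref{lift}).

The form of $S$ is restricted from the aspherical manifold $A$, so its class vanishes on
$\pi_2(S)$. By Theorem~\ref{auroux}, $\pi_j(S)\cong\pi_j(A)=0$ for $1<j<n$. \qed

\smallskip
In positive degrees the subgroup $\MU_*\cdot[\pt]$ maps to zero in homology. Since
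symplectic manifolds are almost complex, we obtain the solution of the second problem.

\begin{cor}\label{steenrod}
Let $X$ be a connected CW complex and let $n\ge1$. A class in $H_{2n}(X;\Z)$ is the
image of the fundamental class of a closed connected symplectic manifold if and only if
it lies in the image of $\MU_{2n}(X)\to H_{2n}(X;\Z)$.
\end{cor}

\begin{remark}{\rm
(i) By a theorem of Milnor (cf.\ \cite{St}), for $n\ge1$ every element of $\MU_{2n}$
contains a smooth projective variety, possibly disconnected. Adding such a variety to
$S$, we see that every element of $\MU_{2n}(X)$ is represented exactly by a closed
symplectic manifold, possibly disconnected.

(ii) Let $M$ be a closed connected almost complex manifold of dimension $2n$. Taking
$x=[M]$, we get a symplectic manifold $S$ and a map $f:S\to M$ of degree one such that
$f_*(c_I(S)\cap[S])=c_I(M)\cap[M]$ in integral homology, for every monomial $c_I$ in the
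Chern classes of degree less than $2n$.}
\end{remark}

\section{Degrees and Examples}\label{examples}

Let $M$ be a closed connected oriented manifold of dimension $2n\ge2$. We denote by
$D(M)$ the set of degrees of the maps to $M$ from closed connected symplectic manifolds
of the same dimension.

\begin{theorem}\label{degrees}
There is an integer $a\ge0$ such that $D(M)=2^a\Z$. If $M$ is stably complex, or if
$H_*(M;\Z)$ has no $2$-torsion, then $D(M)=\Z$.
\end{theorem}

\begin{proof}
By Corollary~\ref{steenrod}, $D(M)$ is the image of $\MU_{2n}(M)$ in
$H_{2n}(M;\Z)=\Z$. So it is a subgroup, equal to $\Z$ if $M$ is stably complex.

The map from the quaternionic bordism spectrum $\mathrm{MSp}$ to $\mathrm{MSO}$ is an
equivalence after inverting two, and it factors through $\MU$. The identity of $M$
defines an oriented bordism class, so $D(M)$ contains a power of two.

If the homology of $M$ has no 2-torsion, then after localization at two the
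Atiyah--Hirzebruch spectral sequence for $\MU_*(M)$ has a torsion-free $E^2$-term. Its
differentials vanish rationally, so it collapses. Hence $D(M)$ also contains an odd
number.
\end{proof}

For $2n\le4$ we always have $D(M)=\Z$, by Theorem~\ref{towers}. This is no longer true
in higher dimensions, even for spin manifolds.

\begin{prop}\label{even}
In every dimension $2n\ge6$ there is an $M$ with $D(M)\subseteq2\Z$. For all large $n$
it can be chosen to be spin.
\end{prop}

\begin{proof}
We use the classical obstructions given by the Milnor operations. Let $Q$ be the one of
degree $d=2^{j+1}-1$ in mod 2 cohomology. It is a derivation, and it multiplies a Thom
class by the Newton polynomial $s_d$ in the Stiefel--Whitney classes. For a closed
$m$-manifold $N$, the top class of the normal Thom space is spherical. It follows that
$$Q(v)=s_d(N)\,v\qquad\text{for all }v\in H^{m-d}(N;\Z_2).$$
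If $N$ is almost complex then $s_d(N)=0$, since $d$ is odd. A map $N\to M$ of odd degree
is an isomorphism on the top mod 2 cohomology. So if such a map exists, naturality and
Poincar\'e duality give $s_d(M)=0$.

For an oriented manifold $s_3=w_3$. This class is non-zero for the Wu manifold
$\mathrm{SU}(3)/\mathrm{SO}(3)$, and hence for its product with $S^{2n-5}$.

For a spin manifold $s_7=w_7$, and $w_7\ne0$ in the cohomology of $\mathrm{BSpin}$.
Choose a connected finite complex with a spin bundle for which $w_7\neq0$. For large $n$
it is homotopy equivalent to a compact $(2n+1)$-manifold $V$ with this stable tangent
bundle and with $(V,\partial V)$ $8$-connected. Then $M=\partial V$ is spin and
$w_7(M)\ne0$.
\end{proof}

As a last example, let $M$ be a closed oriented real hyperbolic manifold of dimension
$2n\ge4$. It is dominated neither by a non-trivial product \cite{KL} nor by a closed
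K\"ahler manifold \cite{CT}. By Theorem~\ref{towers} it is dominated by a tower, which
inherits both properties. In particular there are surface bundles over surfaces which
are dominated by no K\"ahler surface.

\medskip
\noindent{\bf Open questions:}

\begin{itemize}
\item[{\bf 1.}] Does every closed stably complex manifold of even dimension receive a
map of degree one from a tower, or at least from an aspherical symplectic manifold?
Statement $(*)$ gives this when the stable tangent bundle is a line bundle.
\item[{\bf 2.}] Our proof gives no estimate for the genera in Theorem~\ref{towers}.
What is the least Euler characteristic of a surface bundle over a surface which
dominates a hyperbolic 4-manifold?
\item[{\bf 3.}] Can a tower as in Corollary~\ref{universal} be described explicitly by
its monodromy?
\item[{\bf 4.}] Is every smooth complex projective variety the image of an aspherical
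one under a generically finite morphism?
\end{itemize}

\end{document}
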